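\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\newtheorem{defn}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\DD}{\mathsf{D}}

\title{Spectral stability of the Hodge Laplacian in all degrees via atlas transforms on noncollapsed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:} We prove that the eigenvalues and eigenforms of the Hodge Laplacian converge, in every degree, along any noncollapsing Gromov--Hausdorff convergent sequence of closed manifolds with sectional curvature bounded below. This answers a question of Lott. The same holds under a lower Ricci bound if the limit is smooth or, more generally, if the manifolds are uniformly locally acyclic. The limit operator is the intrinsic Hodge Laplacian of the limit space, for which we also prove an $L^2$-Stokes theorem. As in the work of Lamberti and Zaccaron on electromagnetic cavities, forms are pasted together in an atlas common to all the spaces, and the error is controlled by a uniform a priori estimate.

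\section{Introduction}

This paper concerns the behaviour of the spectrum of the Hodge Laplacian $\Delta=dd^*+d^*d$ when the manifold varies in the Gromov--Hausdorff topology. The manifolds are closed, connected, of fixed dimension $n\ge2$, and satisfy
\begin{equation}\label{class}
\Ric\ge-(n-1),\qquad \diam\le D,\qquad \vol\ge v_0>0 .
\end{equation}
We consider the problem
$$\Delta u=\lambda u,\qquad u\ \text{a $p$-form on } M,$$
and list its eigenvalues $\lambda^p_1(M)\le\lambda^p_2(M)\le\dots$ with multiplicity, zero included. For $n=3$ and coclosed $1$-forms this is the equation $\operatorname{curl}\operatorname{curl}u=\lambda u$.

A sequence $M_i$ satisfying \eqref{class} subconverges to a compact metric space $X$, whose singular points may be dense. The question is whether $X$ carries a Hodge Laplacian with discrete spectrum such that
\begin{equation}\label{goal}
\lim_{i\to\infty}\lambda^p_j(M_i)=\lambda^p_j(X)\qquad\text{for all } p \text{ and } j .
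\end{equation}

For $p=0$ this was conjectured by Fukaya \cite{Fu} and proved by Cheeger and Colding \cite{CC3}. Honda \cite{Ho17} proved it for $p=1$ under a two-sided Ricci bound, and this is the closest earlier result. In arbitrary degree, the eigenvalues are continuous under uniform convergence of the metric tensors \cite{Do}. By \cite{AC} this covers sequences with injectivity radius bounded below; see \cite{BMT} for recent estimates in that class. Certain explicit conical degenerations are treated in \cite{AT}.

Lott \cite{Lo} constructed a form Laplacian on Alexandrov spaces and proved that its resolvent is compact under a local bi-Lipschitz hypothesis. He asked whether spectral convergence holds for noncollapsing sequences with sectional curvature bounded below. The difficulty is that for $2\le p\le n-2$ such a bound does not control the curvature term in the Bochner formula, so this formula gives no uniform Gaffney inequality.

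We prove \eqref{goal}, together with the convergence of the eigenforms, in each of the following cases:
\begin{itemize}
\item[(a)] the $M_i$ have sectional curvature $\ge-1$;
\item[(b)] $X$ is a smooth Riemannian manifold or, more generally, its volume density is everywhere close to $1$;
\item[(c)] the $M_i$ are uniformly locally acyclic (Definition~\ref{acyclic}).
\end{itemize}
Case (a) answers Lott's question. Cases (b) and (c) require no curvature bound besides \eqref{class}, and (c) contains the other two. Some hypothesis beyond \eqref{class} is necessary, see Remark~\ref{last}.

Our use of compact convergence follows the work of Lamberti and Zaccaron \cite{LZ} on the curl curl operator in perturbed cavities. Their key idea is that two domains can be compared without a global diffeomorphism. They describe both in one atlas and paste local pull-backs by a partition of unity, obtaining the \emph{Atlas Piola transform}. Combined with a uniform Gaffney inequality, this transform yields compact convergence of the resolvents.

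Here even local diffeomorphisms are unavailable near singular points, and the spaces share only the combinatorics of the atlas and the partition of unity. We use a pasting formula with higher terms which make it commute with $d$. The Gaffney inequality is replaced by a uniform Poincar\'e inequality for closed forms on balls. To prove it, we show that a failure would be confined to a thin tube around the set of vertices of a cone, and we remove the tube by a computation in a product atlas.

The algebra behind our pasting formula is due to Weil \cite{We} and Whitney \cite{Wh}. \v Cech--de Rham arguments were used for eigenvalue estimates in \cite{McG,Ma}. The selection of the cone is a form of Federer's dimension reduction.

Section 2 collects notation and known results. Section 3 constructs the atlas transform. Section 4 derives spectral stability from the uniform Poincar\'e inequality, see Theorem~\ref{stability}. Section 5 proves that inequality, see Theorem~\ref{poincare}, and contains the final statements, Theorems~\ref{main} and~\ref{stokes}.

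\section{Preliminaries and notation}

\subsection{Classes of manifolds}

Let $\mathcal M$ be the class of manifolds satisfying \eqref{class}. By the Bishop--Gromov inequality, $C^{-1}r^n\le\vol B_r(x)\le Cr^n$ in this class for bounded $r$. We write $\|\cdot\|_U$ for the $L^2$-norm on $U$. Forms on manifolds are smooth unless stated otherwise.

\begin{defn}\label{acyclic}
A family $\mathcal C\subset\mathcal M$ is \emph{uniformly locally acyclic} if there are $\Lambda\ge1$ and $r_0\in(0,1]$ with the following property. For all $M\in\mathcal C$, $x\in M$ and $r\le r_0$, the ball $B_r(x)$ is orientable, and every closed form of positive degree on $B_{\Lambda r}(x)$ is exact on $B_r(x)$.
\end{defn}

\begin{defn}
Let $1\le p\le n$. The family $\mathcal C$ satisfies the \emph{uniform Poincar\'e inequality} $(P_p)$ if there are $\Lambda,r_0,C$ such that, for all $M\in\mathcal C$, $x\in M$ and $r\le r_0$, every closed $p$-form $\omega$ on $B_{\Lambda r}(x)$ has a primitive $\alpha$ on $B_r(x)$ with
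$$\|\alpha\|_{B_r(x)}\le Cr\|\omega\|_{B_{\Lambda r}(x)} .$$
\end{defn}

Both conditions persist if $\Lambda$ increases or $r_0$ decreases. We use the same $\Lambda,r_0$ for all the conditions in force.

\subsection{Limit spaces}

A \emph{blow-up sequence} is a pointed Gromov--Hausdorff convergent sequence $(M_i,o_i)\to(X,o)$, where $M_i$ is a member of $\mathcal C$ with distances multiplied by $t_i\to\infty$. Let $\mathcal V(z,r)$ be the ratio of $\mathcal H^n(B_r(z))$ to the volume of a Euclidean $r$-ball. The density at $z$ is $\Theta(z)=\lim_{r\to0}\mathcal V(z,r)$. The next theorem is from \cite{Co,CC0,CC1}; its last assertion is the cone-splitting principle, see \cite{CJN}.

\begin{theorem}\label{cones}
Along convergent sequences in $\mathcal M$, and along blow-up sequences, the volumes of balls converge to the $\mathcal H^n$-measures of the limit balls. In the limit $X$ of a blow-up sequence, $\mathcal V(z,r)$ is at most $1$ and nonincreasing in $r$. If it is constant in $r$, then $X$ is a metric cone with vertex $z$. In that case $X=\R^k\times Z$, where $Z$ is a metric cone with vertex $*$, and the set of all vertices of $X$ is $\R^k\times\{*\}$.
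\end{theorem}

For the following result see \cite[Proposition 7.7, Theorem 7.10 and its proof]{CJN}.

\begin{theorem}\label{charts}
For every $\varepsilon>0$ there is $\eta=\eta(n,\varepsilon)>0$ such that the following holds. Let $\Ric\ge-\eta$, and let $B_{1/\eta}(x)$ be $\eta$-close to the Euclidean ball of the same radius in the pointed Gromov--Hausdorff sense. Then there is a harmonic map $u:B_4(x)\to\R^n$ with $u(x)=0$ which is a diffeomorphism onto its image and satisfies
$$|du|\le C(n),\qquad \big||u(y)-u(y')|-d(y,y')\big|\le\varepsilon .$$
Moreover, for $y\in B_3(x)$ and $r\le1$ there is a matrix $T$ such that, on $B_r(y)$, the Gram matrix $G$ of the differentials of the components of $Tu$ is bounded by $C(n)$ and the mean of $|G-I|$ is at most $\varepsilon$.
\end{theorem}

Let now $M_i\in\mathcal M$ converge to $X$. By \cite{Ch,CC3}, $(X,\mathcal H^n)$ has a measurable Euclidean cotangent bundle of rank $n$, generated by the differentials of Lipschitz functions. The differential of functions obeys the chain rule and is closable in $L^2$. A \emph{Lipschitz form} is a finite sum of forms $f_0\,df_1\wedge\dots\wedge df_p$ with Lipschitz $f_l$. We define $d$ on $X$ as the $L^2$-closure of
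$$f_0\,df_1\wedge\dots\wedge df_p\longmapsto df_0\wedge df_1\wedge\dots\wedge df_p .$$
Theorem~\ref{transform} shows that this makes sense. As for any Hilbert complex \cite{BL}, the operator $Q=d-d^*$ is skew-adjoint on $\dom d\cap\dom d^*$. The \emph{Hodge Laplacian of $X$} is $\Delta_X=-Q^2$. If $X$ is a smooth closed manifold, this is the usual operator.

Fix a countable dense set of points $a\in X$, and points $a_i\in M_i$ converging to them. Enumerate as $h_1,h_2,\dots$ the functions obtained from the $d(a,\cdot)$ by the heat flow at rational times $t\in(0,1]$. Let $h_{l,i}$ be the corresponding functions on $M_i$. They are smooth and $e^{(n-1)t}$-Lipschitz, and they differ from $d(a_i,\cdot)$ by at most $C\sqrt t$.

By \cite{AH,Ho15}, $h_{l,i}\to h_l$ uniformly, and the products $\langle dh_{l,i},dh_{l',i}\rangle$ converge strongly. In particular, for every continuous function $F$ of finitely many variables,
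\begin{equation}\label{gamma}
\int_{M_i}F\big((h_{l,i})_l,\langle dh_{l,i},dh_{l',i}\rangle_{l,l'}\big)\longrightarrow\int_XF\big((h_l)_l,\langle dh_l,dh_{l'}\rangle_{l,l'}\big).
\end{equation}

\subsection{Cochains}

A $q$-cochain on a simplicial complex $K$ is a real function of the ordered tuples $\sigma=(a_0,\dots,a_q)$ of vertices lying in a common simplex. Repetitions are allowed, and no antisymmetry is required. We denote the coboundary by $\delta$ and the $\ell^2$-norm by $|\cdot|$. There are finitely many complexes with a given number of vertices. Hence, on a finite complex,
\begin{equation}\label{finite}
\text{every coboundary $c$ equals $\delta b$ with } |b|\le C|c|,
\end{equation}
where $C$ depends only on the degree and the number of vertices.

Let $f,g$ be maps between the vertex sets of two complexes such that $f(\sigma)\cup g(\sigma)$ is a simplex for each simplex $\sigma$. The prism operator
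$$(H_{f,g}c)(a_0,\dots,a_q)=\sum_{j=0}^q(-1)^jc(fa_0,\dots,fa_j,ga_j,\dots,ga_q)$$
satisfies
\begin{equation}\label{prism}
\delta H_{f,g}+H_{f,g}\delta=g^*-f^* .
\end{equation}
For a discrete metric space $E$, let $K_T(E)$ be the complex of finite subsets of diameter at most $T$. Products of discrete spaces carry the maximum metric.

\section{An atlas transform commuting with the differential}

\begin{defn}
An \emph{atlas} of size $s$ and parameter $\kappa\ge1$ in $M$ is a finite complex $K$ with a point $x_a\in M$ for each vertex $a$. We require that every ball of radius $s$ contain $x_a$ for at most $\kappa$ vertices, and that $d(x_a,x_b)\le\kappa s$ whenever $a,b$ lie in a common simplex.

A smooth partition of unity $(\psi_a)$ on an open set $U$ is \emph{subordinate} to the atlas if $\supp\psi_a\subset B_{\kappa s}(x_a)$, $|d\psi_a|\le\kappa/s$, and $\{a:x\in\supp\psi_a\}$ is a simplex for every $x\in U$.
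\end{defn}

The basic example, which we call a \emph{standard atlas} on $U$, is the following. The points $x_a\in U$ are $s/4$-separated and the balls $B_{3s/2}(x_a)$ cover $U$. The complex contains all sets of diameter at most $8s$ and none of diameter greater than $12s$. Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. Take smooth $2$-Lipschitz functions $f_a$ within $s/2$ of $d(x_a,\cdot)$, and put
\begin{equation}\label{partition}
\psi_a=\chi(f_a/s)\Big/\sum_b\chi(f_b/s).
\end{equation}
Here $\kappa$ depends only on $n,v_0,D$.

Given $\kappa$, set
$$R_n=3\kappa,\qquad R_{q-1}=\Lambda(R_q+\kappa),\qquad R=R_0 .$$
We always assume $Rs\le r_0$. We consider cochains $\xi^q$ with values in forms, where $\xi^q_\sigma$ is defined on $B_{R_qs}(x_{a_0})$. The total differential is $\DD\xi^q=\delta\xi^q+(-1)^qd\xi^q$, and $(\delta\xi^q)_\sigma$ is defined on the ball of radius $(R_q-\kappa)s$. A form on $M$ is regarded as a $0$-cochain by restriction, and a real cochain as a cochain of constant functions.

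\begin{defn}
The \emph{atlas transform} of $\xi^q$ is the form on $U$ given by
$$W\xi^q=\sum_{\sigma=(a_0,\dots,a_q)}\psi_{a_0}\,d\psi_{a_1}\wedge\dots\wedge d\psi_{a_q}\wedge\xi^q_\sigma .$$
\end{defn}

For $q=0$ this is the pasting of local forms by a partition of unity, as in \cite{LZ}. From $\sum\psi_a=1$ and $\sum d\psi_a=0$ we get
\begin{equation}\label{commute}
dW=W\DD .
\end{equation}
Each vertex lies in boundedly many simplices. Thus a real $q$-cochain $b$ satisfies
\begin{equation}\label{Wbound}
\|Wb\|_U\le Cs^{n/2-q}|b|,\qquad \sup_U|Wb|\le Cs^{-q}|b| .
\end{equation}
These estimates and the next two lemmas are scale invariant, so they also apply along blow-up sequences.

\begin{lemma}\label{coboundary}
Let $1\le p\le n$. Assume that, for $r\le r_0$, closed forms of degrees $1,\dots,p-1$ on a ball of radius $\Lambda r$ are exact on the concentric ball of radius $r$. Let $\xi=\sum_{q<p}\xi^q$, where $\xi^q$ has values in $(p-1-q)$-forms. Suppose that
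$$\DD\xi=d\gamma-c,$$
where $\gamma$ is a $(p-1)$-form on $M$ and $c$ is a real $p$-cochain. Then $c=\delta b$ for a real cochain $b$. One can arrange that $b(\sigma)=0$ whenever $\xi_\tau=0$ for all subtuples $\tau$ of $\sigma$ and $\gamma=0$ on $B_{Rs}(x_a)$ for all $a\in\sigma$.
\end{lemma}

\begin{proof}
We have $\DD(\xi-\gamma)=-c$, so the forms $\xi^0_a-\gamma$ are closed. If $p>1$, take primitives $\eta^0_a$ on the balls of radius $R_0s/\Lambda$ and subtract $\DD\eta^0$ from $\xi-\gamma$. The result has the same total differential and no component of cochain degree $0$. Its component of degree $1$ therefore consists of closed forms. They are defined on balls of radius $(R_0/\Lambda-\kappa)s=R_1s$.

After $p-1$ such steps we are left with a cochain $-b$ of constant functions, and $\delta b=c$. For the last assertion, always choose zero as the primitive of zero.
\end{proof}

\begin{lemma}\label{decompose}
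Assume $(P_q)$ for $1\le q<p$. Let $\omega$ be a closed $p$-form on $M$ with primitives $\xi^0_a$ on the balls $B_{Rs}(x_a)$, and put $e_a=s^{-1}\|\xi^0_a\|$. Then
$$\omega=Wc+d\beta\quad\text{on } U,$$
where $c$ is a real cocycle and
$$|c(\sigma)|\le Cs^{p-n/2}\sum_{a\in\sigma}e_a,\qquad \|\beta\|_U\le Cs\Big(\sum_ae_a^2\Big)^{1/2}.$$
The constant depends only on $\kappa$ and the family $\mathcal C$. If $\omega$ is exact on $M$, then $c$ is a coboundary.
\end{lemma}

\begin{proof}
For $q=1,\dots,p-1$ in turn, $\delta\xi^{q-1}$ consists of closed $(p-q)$-forms, defined on balls of radius at least $\Lambda R_qs$. By $(P_{p-q})$ we can solve
$$(-1)^qd\xi^q=-\delta\xi^{q-1},\qquad \|\xi^q_\sigma\|\le Cs^{q+1}\sum_{a\in\sigma}e_a .$$
Then $c=-\delta\xi^{p-1}$ is a cocycle of constant functions. Its bound follows from the lower bound for the volume of balls. For $\xi=\sum\xi^q$ we have $\DD\xi=\omega-c$. So \eqref{commute} gives the decomposition with $\beta=W\xi$, and the bound for $\beta$ follows from the bounded overlap of the supports. The last assertion is Lemma~\ref{coboundary}.
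\end{proof}

\begin{cor}\label{split}
Assume $(P_p)$ for all $p$, and take a standard atlas of size $s$ on $M\in\mathcal C$. Every closed form $z$ can be written as
\begin{equation}\label{split1}
z=Wc+d\gamma,\qquad \delta c=0,\quad \|Wc\|\le C\|z\|,\quad\|\gamma\|\le Cs\|z\|,\quad |c|\le C_s\|z\| .
\end{equation}
Every form $u$ can be written as
\begin{equation}\label{split2}
u=Wb+\beta+z,\qquad dz=0,\quad\|dWb\|\le C\|du\|,\quad\|\beta\|\le Cs\|du\|,\quad|b|\le C_s\|du\| .
\end{equation}
The constants are independent of $M$, and $C$ is also independent of $s$.
\end{cor}

\begin{proof}
In degree $0$, \eqref{split1} is trivial. In positive degree, apply Lemma~\ref{decompose} with the primitives given by $(P_p)$, for which $\sum e_a^2\le C\|z\|^2$, and use \eqref{Wbound}. For \eqref{split2}, decompose $du=Wc+d\beta$ in this way and write $c=\delta b$ by \eqref{finite}. In degree $n$ take $z=u$.
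\end{proof}

We next transfer forms from a limit $X$ to the manifolds $M_i$. A \emph{test form} is a smooth form $\theta$ on some $\R^l$. We put
$$P_i\theta=(h_{1,i},\dots,h_{l,i})^*\theta,\qquad P\theta=(h_1,\dots,h_l)^*\theta .$$
The correspondence $P\theta\mapsto P_i\theta$ plays the role of the Atlas Piola transform. Clearly $dP_i=P_id$.

\begin{theorem}\label{transform}
Let $M_i\in\mathcal M$ converge to $X$.
\begin{itemize}
\item[(i)] For all test forms, $\langle P_i\theta,P_i\theta'\rangle\to\langle P\theta,P\theta'\rangle$ and $\int|P_i\theta|\to\int|P\theta|$. Moreover $\sup_i\|d^*P_i\theta\|<\infty$.
\item[(ii)] For each small $s$ and all large $i$, there are standard atlases of size $s$ on the $M_i$ with a common complex $K$. Their transforms on real cochains are $W_ib=P_i\theta_b$, where the test form $\theta_b$ is linear in $b$ and independent of $i$.
\item[(iii)] The operator $d$ on $X$ is well defined. The forms $P\theta$ are dense in $L^2$ and are a core for $d$, and $dP\theta=Pd\theta$. The forms $W_Xb:=P\theta_b$ satisfy $dW_Xb=W_X\delta b$.
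\end{itemize}
\end{theorem}

\begin{proof}
(i) The limits follow from \eqref{gamma}. For fixed $l$, the norms $\|\Delta h_{l,i}\|$ are bounded by the spectral theorem. So the Hessians of the $h_{l,i}$ are bounded in $L^2$, by the Bochner formula for functions. Since $|\nabla P_i\theta|\le C(1+\sum_l|\nabla^2h_{l,i}|)$, with a finite sum, the last claim follows.

(ii) Choose a finite $s/2$-separated, $s$-dense subset $E$ of our countable dense set, and let $K=K_{10s}(E)$. In \eqref{partition}, take for $f_a$ the heat flow of $d(a_i,\cdot)$ at a fixed small rational time. For large $i$ the denominator is at least $1$. Hence each $\psi_a$ is a fixed smooth function of finitely many $h_{l,i}$.

(iii) Let $f$ be Lipschitz on $X$, and let $\psi_a$ be the limits of the functions in (ii). The functions $\sum_af(a)\psi_a$ have uniformly bounded differentials and converge uniformly to $f$ as $s\to0$. By Mazur's lemma, the differentials of suitable convex combinations converge to $df$ in $L^2$ and remain uniformly bounded.

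Taking products, we see that the closure of $\{(P\theta,Pd\theta)\}$ contains each Lipschitz form paired with its formal differential. In particular the $P\theta$ are dense. This closure is the graph of an operator, because (i) gives
$$|\langle Pd\theta,P\theta'\rangle|=\lim_i|\langle P_i\theta,d^*P_i\theta'\rangle|\le C(\theta')\|P\theta\| .$$
Finally $P_i(d\theta_b-\theta_{\delta b})=0$ by \eqref{commute}, so $P(d\theta_b-\theta_{\delta b})=0$ by (i).
\end{proof}

\section{Spectral stability}

Let $M_i\in\mathcal M$ converge to $X$. We compare the $L^2$-spaces as in \cite[Section 2]{KS}.

\begin{defn}
Square integrable forms $u_i$ on $M_i$ \emph{converge weakly} to a form $u$ on $X$, written $u_i\wto u$, if $\sup\|u_i\|<\infty$ and $\langle u_i,P_i\theta\rangle\to\langle u,P\theta\rangle$ for all test forms. They \emph{converge strongly}, written $u_i\to u$, if in addition $\|u_i\|\to\|u\|$.
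\end{defn}

The usual Hilbert space facts hold. Bounded sequences have weakly convergent subsequences, and the norm is weakly lower semicontinuous. Every $u$ is a strong limit. Inner products converge when one factor converges weakly and the other strongly. If $b_i\to b$ are cochains on the complex of Theorem~\ref{transform}, then $W_ib_i\to W_Xb$.

We use the standard criterion of compact convergence, see \cite{Va} and \cite[Section 2]{KS}.

\begin{theorem}\label{vainikko}
Let $S_i=(1+\Delta_{M_i})^{-1}$ and $S=(1+\Delta_X)^{-1}$ on $p$-forms. Suppose that, along any subsequence, $f_i\wto f$ implies $S_if_i\to Sf$. Then $S$ is compact and $\lambda^p_j(M_i)\to\lambda^p_j(X)$ for all $j$. Along a subsequence, any ordered orthonormal bases of eigenforms converge strongly, term by term, to an orthonormal basis of eigenforms of $\Delta_X$.
\end{theorem}

\begin{lemma}\label{compact}
Assume that $\{M_i\}$ satisfies $(P_p)$ for all $p$. Let $u_i$ be forms of class $H^1$ with $u_i\wto u$ and $du_i\wto w$. Then $u\in\dom d$ and $du=w$. If also $\sup\|d^*u_i\|<\infty$, then $u_i\to u$.
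\end{lemma}

\begin{proof}
We may assume that the $u_i$ are smooth, and we may pass to subsequences. Apply \eqref{split2} with a common atlas of size $s$, and then \eqref{split1} with one of size $s'$:
$$u_i=W_ib_i+\beta_i+z_i,\qquad z_i=W_i'c_i+d\gamma_i .$$
Here $\|\beta_i\|\le Cs$, $\|dW_ib_i\|\le C$, $\|z_i\|+\|W_i'c_i\|\le C_s$ and $\|\gamma_i\|\le C_ss'$. Let $s,s'$ range over a sequence tending to zero. By a diagonal argument we may assume that $b_i\to b$, $c_i\to c$, $\beta_i\wto\beta$ and $z_i\wto z$ for all $s,s'$.

Fix $s$. The forms $W'_Xc$ are closed, they are bounded uniformly in $s'$, and
$$|\langle z-W_X'c,P\theta\rangle|\le C_ss'\sup_i\|d^*P_i\theta\| .$$
So they converge weakly to $z$ as $s'\to0$, and $z\in\ker d$. Therefore $u-\beta=W_Xb+z$ lies in $\dom d$. Its differential $dW_Xb$ satisfies
$$\|dW_Xb\|\le C,\qquad |\langle w-dW_Xb,P\theta\rangle|\le Cs\sup_i\|d^*P_i\theta\| .$$
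Let $s\to0$. Since the graph of $d$ is weakly closed, $u\in\dom d$ and $du=w$.

For the second claim, write
$$\|u_i\|^2=\langle u_i,W_ib_i+W_i'c_i\rangle+\langle u_i,\beta_i\rangle+\langle d^*u_i,\gamma_i\rangle .$$
Letting $i\to\infty$ and then $s'\to0$, we get
$$\limsup\|u_i\|^2\le\langle u,u-\beta\rangle+Cs\le\|u\|^2+Cs .$$
It remains to let $s\to0$.
\end{proof}

\begin{theorem}\label{stability}
Let $M_i\in\mathcal M$ converge to $X$, and assume that $\{M_i\}$ satisfies $(P_p)$ for $p=1,\dots,n$. Then the conclusions of Theorem~\ref{vainikko} hold in every degree. Moreover, for large $i$ the space of harmonic $p$-forms on $X$ has dimension $b_p(M_i)$.
\end{theorem}

\begin{proof}
Let $f_i\wto f$ and $u_i=(1\pm Q_i)^{-1}f_i$, where $Q_i=d-d^*$ on $M_i$. Then
$$\|u_i\|^2+\|du_i\|^2+\|d^*u_i\|^2=\|f_i\|^2 .$$
Apply Lemma~\ref{compact} in each degree. Along a subsequence, $u_i\to u\in\dom d$, $du_i\wto du$ and $d^*u_i\wto g$. Passing to the limit in $\langle d^*u_i,P_i\theta\rangle=\langle u_i,P_id\theta\rangle$ gives $u\in\dom d^*$ and $d^*u=g$, because the $P\theta$ are a core. Hence $u=(1\pm Q)^{-1}f$, and the whole sequence converges. Since $S_i=(1-Q_i)^{-1}(1+Q_i)^{-1}$, Theorem~\ref{vainikko} applies.

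By \eqref{split2} with a fixed $s$, every exact form $du$ on $M_i$ has the primitive $Wb+\beta$, of norm at most $C\|du\|$. So no positive eigenvalue tends to zero, and the last claim follows from the Hodge theorem.
\end{proof}

\section{Uniform Poincar\'e inequalities and applications to lower curvature bounds}

We now show that the hypothesis of Theorem~\ref{stability} follows from its purely topological part.

\begin{theorem}\label{poincare}
A uniformly locally acyclic family $\mathcal C\subset\mathcal M$ satisfies $(P_p)$ for $p=1,\dots,n$.
\end{theorem}

We begin with almost Euclidean balls, where forms can be pulled back in a single chart. The chart need not be uniformly bi-Lipschitz, but the Sobolev embedding compensates for this.

\begin{lemma}\label{flat}
Under the assumptions of Theorem~\ref{charts} with $\varepsilon=\varepsilon(n)$ small, some open set diffeomorphic to a ball lies between $B_1(x)$ and $B_2(x)$. Every closed form $\omega$ of degree $p\ge1$ on $B_2(x)$ has a primitive $\alpha$ on $B_1(x)$ with $\|\alpha\|_{B_1(x)}\le C(n)\|\omega\|_{B_2(x)}$.
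\end{lemma}

\begin{proof}
The map $u$ is open and distorts distances by at most $\varepsilon$. So the image of a ball of radius $\rho$ compactly contained in $B_4(x)$ contains the Euclidean ball of radius $\rho-\varepsilon$ about the image of its centre. In particular, the Euclidean ball $\mathbb B$ of radius $3/2$ about $0$ satisfies $u(B_1(x))\subset\mathbb B\subset u(B_2(x))$.

Let $J=|du_1\wedge\dots\wedge du_n|$. We claim that, for any given $\nu>0$,
\begin{equation}\label{jacobian}
\int_{B_2(x)}J^{-\nu}\le C(n,\nu)\qquad\text{if }\varepsilon\le\varepsilon(n,\nu).
\end{equation}
We use a stopping time argument of John--Nirenberg type. Cover $B_2(x)$ by boundedly many dyadic cubes in the sense of \cite{Chr}, of a fixed small size. Write $J_F$ for the mean of $J$ on a cube $F$. For the initial cubes $J_F\ge c(n)$, since $\int_FJ$ is the volume of $u(F)$.

In Theorem~\ref{charts} we have $|\det T|J=\sqrt{\det G}$. Hence, for these cubes and all their descendants,
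$$\int_F|J-J_F|\le C\varepsilon J_F\vol F .$$
It follows that the maximal subcubes $F'\subset F$ with $J_{F'}<J_F/2$ have total volume at most $C\varepsilon\vol F$. Comparison with their parents gives $J_{F'}\ge J_F/4$. Outside them, $J\ge J_F/2$ almost everywhere. Iterating, we find
$$\vol\big(F\cap\{J<4^{-l}J_F\}\big)\le(C\varepsilon)^l\vol F ,$$
which proves \eqref{jacobian}.

Put $a=2n/(n+1)$ and $b=2n/(n-1)$, so that $1<a<2<b$ and $W^{1,a}(\mathbb B)\subset L^b(\mathbb B)$. Let $\tilde\omega=(u^{-1})^*\omega$. Since $|(du)^{-1}|\le C/J$, H\"older's inequality and \eqref{jacobian} give
$$\int_{\mathbb B}|\tilde\omega|^a\le C\int_{B_2(x)}J^{1-pa}|\omega|^a\le C\|\omega\|_{B_2(x)}^a .$$
The averaged homotopy operator of \cite{IL}, which maps $L^a(\mathbb B)$ boundedly to $W^{1,a}(\mathbb B)$, gives a smooth primitive $\tilde\alpha$ with $\|\tilde\alpha\|_{L^b}\le C\|\tilde\omega\|_{L^a}$. For $\alpha=u^*\tilde\alpha$ we obtain
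$$\|\alpha\|_{B_1(x)}^2\le C\|\tilde\alpha\|_{L^b}^2\Big(\int_{B_2(x)}J^{-2/(b-2)}\Big)^{1-2/b}\le C\|\omega\|^2_{B_2(x)} .\qedhere$$
\end{proof}

We prove Theorem~\ref{poincare} by induction. Until the end of its proof, $p\ge1$ is fixed and $(P_q)$ is assumed for $1\le q<p$.

For an exact $p$-form $\omega$ on $M$ and a ball $B$, let $\mu(\omega,B)$ be the least $L^2$-norm of a primitive on $B$. The minimizing primitive is coclosed, hence smooth. Set $L=6n$. For $r\le r_0$, let $A(x,r)$ be the least constant such that
$$\mu(\omega,B_r(x))\le A(x,r)\,r\,\|\omega\|_{B_{Lr}(x)}\quad\text{for all exact $p$-forms $\omega$ on } M .$$
This quantity is scale invariant.

It suffices to bound $A$ uniformly on $\mathcal C$. Indeed, if $2Lr\le r_0$, a closed form on $B_{2L\Lambda r}(x)$ has a primitive on $B_{2Lr}(x)$. Cutting off this primitive, we see that the form agrees on $B_{Lr}(x)$ with an exact form on $M$.

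There is a nondecreasing function $C_0$ such that
\begin{equation}\label{glue}
A(x,r)\le C_0(r/\rho)\sup_{y\in B_r(x)}A(y,\rho)\qquad\text{for }0<\rho\le r/L .
\end{equation}
To see this, apply Lemma~\ref{decompose} with minimal primitives and a standard atlas of size $\rho/R$ on $B_r(x)$. Then use \eqref{finite} and \eqref{Wbound}. By \eqref{glue} and Lemma~\ref{flat}, $A$ is bounded on each fixed manifold.

\begin{lemma}\label{reduce}
If $A$ is not uniformly bounded on $\mathcal C$, there is a blow-up sequence $(M_i,o_i)\to(X,o)$ with the following properties.
\begin{itemize}
\item[(i)] $A_i:=A(o_i,1)\to\infty$, and $A(y,r)\le2A_i$ for $y\in B_L(o_i)$ and $r\le1/2$.
\item[(ii)] $X=\R^k\times Z$, where $Z$ is a cone with vertex $*$, $m:=n-k\ge1$, and $d(o,(0,*))\le1$.
\item[(iii)] If $z_i\to z$ and $\overline B_r(z)$ does not meet $\R^k\times\{*\}$, then $A(z_i,r)$ is bounded.
\end{itemize}
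\end{lemma}

\begin{proof}
Call a point $z$ in the limit of a blow-up sequence \emph{bad} if, along a subsequence, $A(z_i,r_i)\to\infty$ for some $z_i\to z$ and $r_i\to0$. Using \eqref{glue} with $\rho\to0$ slowly, we see that
\begin{equation}\label{bad}
\text{if $z_i\to z$ and $A(z_i,r)$ is unbounded, then $\overline B_r(z)$ contains a bad point.}
\end{equation}
By assumption $A(x_i,r_i)\to\infty$ along some sequence in $\mathcal C$, and by \eqref{glue} we may suppose $r_i\to0$. Rescaling by $1/r_i$ and using \eqref{bad}, we find that bad points exist. Let $\Theta^*$ be the supremum of their densities, over all blow-up sequences.

Fix $l\in\mathbb N$. Choose a blow-up sequence, a bad point $z$ and a radius $\rho\le1$ with $\mathcal V(z,\rho)>\Theta^*-1/l$. Start from the pair $(y,r)=(z_i,r_i)$ in the definition of a bad point. Whenever $A(y',r')>2A(y,r)$ for some $y'\in B_{Lr}(y)$ and $r'\le r/2$, replace $(y,r)$ by $(y',r')$. The process stops, since $A$ is bounded on $M_i$, and it moves the centre by at most $2Lr_i$. For $i$ large we have $t_i\ge l$, and the final pair satisfies
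$$A(y,r)\ge l,\qquad r\le\rho/l,\qquad\mathcal V(y,\rho)>\Theta^*-1/l .$$
Rescale this manifold by $1/r$ and take $y$ as base point. Letting $l\to\infty$ along a subsequence gives a blow-up sequence satisfying (i).

By the Bishop--Gromov inequality, its limit satisfies $\mathcal V(o,r)\ge\Theta^*$ for all $r$. The limit of $\mathcal V(z,r)$ as $r\to\infty$ does not depend on $z$. By monotonicity, $\mathcal V(z,r)\ge\Theta^*$ for all $z$ and $r$. At a bad point we also have $\Theta(z)\le\Theta^*$, so $\mathcal V(z,\cdot)$ is constant. By Theorem~\ref{cones}, every bad point is a vertex of $X$.

By \eqref{bad}, there is a bad point in $\overline B_1(o)$. Since Lemma~\ref{flat} excludes $X=\R^n$, we obtain (ii). Statement (iii) follows from \eqref{bad}.
\end{proof}

Fix such a sequence. We construct atlases adapted to the product $\R^k\times Z$. Write $|z|=d(z,*)$, and let $z\mapsto tz$ be the dilations of $Z$. Let $V$ be a maximal $1$-separated subset of $Z$. Let $(\mathbf u,\mathbf z)$ be the components of Gromov--Hausdorff approximations from large balls of $M_i$ to $\R^k\times Z$.

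Given $s\in(0,1]$, we attach to $(l,v)\in\Z^k\times V$ points $x_{(l,v)}\in M_i$ converging to $(sl,sv)$. Then every finite part of $K_T(\Z^k\times V)$ is, for large $i$, an atlas of size $s$. Its parameter depends on $T$, but not on $s$, $i$ or the chosen part.

On a ball of any fixed radius about $o_i$, and for large $i$, there are smooth partitions of unity $(\zeta_l)_{l\in\Z^k}$ and $(\varphi_v(\cdot,t))_{v\in V}$, $t\in[s,1]$, such that
\begin{equation}\label{product}
\begin{gathered}
\supp\zeta_l\subset\{|\mathbf u-sl|_\infty\le4s\},\qquad|d\zeta_l|\le C/s,\\
\supp\varphi_v(\cdot,t)\subset\{d(\mathbf z,tv)\le4t\},\qquad|d_x\varphi_v|\le C/t,\qquad|\partial_t\varphi_v|\le C(1+|v|)/t .
\end{gathered}
\end{equation}
Indeed, the function $f_v((u,z),t)=d(z,tv)$ is $1$-Lipschitz on $X$ and $|v|$-Lipschitz in $t$. Transfer it to $M_i$ as $\min_y\big(f_v(y,t)+d(\cdot,y_i)\big)$, where $y$ ranges over a fine finite net and $y_i\to y$. Then smooth it, and apply \eqref{partition} with $t$ in place of $s$. The $\zeta_l$ are obtained in the same way from $|u-sl|_\infty$.

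For $T\ge10$, the products $\zeta_l\varphi_v(\cdot,s)$ are subordinate to the atlas above. We denote their transform by $W$. We write $W^t$ for the transform of real cochains on $K_{10}(V)$ defined by $\varphi(\cdot,t)$. If $\pi$ is the projection to $V$, then $W\pi^*=W^s$.

\begin{lemma}\label{vanish}
There is an integer $T\ge10$ with the following property. If $p<m$, every finitely supported $p$-cocycle $\bar c$ on $K_T(V)$ restricts on $K_{10}(V)$ to the coboundary of a finitely supported cochain.
\end{lemma}

\begin{proof}
For a $q$-cochain $g$ on $K_T(E)$, define a $(q+1)$-cochain on $K_T(\Z\times E)$ by
$$(\mathcal Eg)\big((l_0,a_0),\dots,(l_{q+1},a_{q+1})\big)=(1_{l_1>0}-1_{l_0>0})\,g(a_1,\dots,a_{q+1}).$$
This is a cup product with a cocycle, and it sends finitely supported cocycles to finitely supported cocycles. Let $\iota_l(a)=(l,a)$ and $\mathcal I=\sum_lH_{\iota_l,\iota_{l+1}}$. On finitely supported cochains, $\mathcal I\delta=-\delta\mathcal I$ by \eqref{prism}, and $\mathcal I\mathcal Eg=g$. So it suffices to show that $c=\mathcal E^k\bar c$ is, on $K_{10}(\Z^k\times V)$, the coboundary of a finitely supported cochain. The degree of $c$ is $p'=p+k<n$.

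Take $s=1$, and use the atlas given by a large finite part of $K_{10}(\Z^k\times V)$, with the partition of unity defined on a still larger ball. The form $Wc$ is closed and compactly supported in a ball $B_\rho(o_i)$, with $\rho$ independent of $i$. For large $i$, the ball $B_{\Lambda\rho}(o_i)$ is orientable, and the restriction $H^{n-p'}(B_{\Lambda\rho})\to H^{n-p'}(B_\rho)$ vanishes. By Poincar\'e duality, so does $H^{p'}_c(B_\rho)\to H^{p'}_c(B_{\Lambda\rho})$. Thus $Wc=d\gamma$, with $\gamma$ compactly supported in $B_{\Lambda\rho}(o_i)$.

For a tuple $\sigma=(a_0,\dots,a_q)$ of the atlas with $q<p'$, put
$$\xi^q_\sigma=(-1)^qW\big(c(\sigma,\cdot)\big).$$
Choose $T$ so large that $\sigma$, together with the vertices whose partition functions are nonzero somewhere on $B_R(x_{a_0})$, always spans a simplex of $K_T$. This choice is independent of $\bar c$. The identity $\delta c=0$ gives
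$$d\xi^0=Wc,\qquad(-1)^qd\xi^q=-\delta\xi^{q-1},\qquad\delta\xi^{p'-1}=-c .$$
Thus $\DD\xi=d\gamma-c$. By Lemma~\ref{coboundary}, which needs only acyclicity, $c=\delta b$. The cochain $b$ vanishes outside a bounded set that does not depend on the finite part chosen. Take that part large enough and extend $b$ by zero.
\end{proof}

Fix this $T$. For $N\in\mathbb N$, let $I=\{-3N,\dots,3N\}$ and $V^N=\{v\in V:|v|\le3N\}$.

\begin{lemma}\label{contract}
Every $p$-cocycle $c$ on $K_T(I^k\times V^N)$ can be written as
$$c=\delta b+\pi^*\bar c,\qquad|b|\le CN|c|,\qquad|\bar c|\le N^{-k/2}|c|,$$
where $\bar c$ is the restriction of $c$ to a slice $\{l\}\times V^N$ and $C$ is independent of $N$. If $c$ is supported on tuples all of whose vertices satisfy $|v|\le\rho$, then so is $b$.
\end{lemma}

\begin{proof}
For $k=0$ take $b=0$. Otherwise write the vertex set as $I\times E$. Choose $\tau\in I$ such that the restriction $c'$ of $c$ to $\{\tau\}\times E$ satisfies $|c'|\le N^{-1/2}|c|$. Let $f_j$ act on $I$ as the nearest point projection onto $I\cap[\tau-j,\tau+j]$, and on $E$ as the identity. The pairs $f_j,f_{j+1}$ are admissible in \eqref{prism}, so
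$$c=\delta Hc+f_0^*c,\qquad H=\sum_{j=0}^{6N-1}H_{f_j,f_{j+1}} .$$

The absolute row sums of the matrix of $H$ are at most $CN$. For the column sums, fix a tuple $\sigma'$ and count the pairs $(j,\sigma)$ whose prism contains $\sigma'$. Suppose first that the interval spanned by $\sigma$ in $I$ meets $[\tau-j,\tau+j]$. Then $\sigma$ is within distance $T$ of $\sigma'$, which leaves $O(1)$ choices of $\sigma$ and $6N$ choices of $j$. In the other case $\sigma'$ determines $j$ up to two values, and there are $O(N)$ choices of $\sigma$. By Schur's test, $|Hc|\le CN|c|$.

The cochain $f_0^*c$ is the pull-back of $c'$ from $E$, and this pull-back multiplies norms by at most $CN^{1/2}$. Repeating the argument with $c'$ in the remaining directions proves the estimates. None of these operations changes the set of $V$-components of a tuple, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{poincare}]
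Suppose that $A$ is not uniformly bounded, and take the sequence of Lemma~\ref{reduce}. Put $B^i=B_1(o_i)$. Choose exact $p$-forms $\omega_i$ with
\begin{equation}\label{normal}
\mu(\omega_i,B^i)=1,\qquad\|\omega_i\|_{B_L(o_i)}\le2/A_i .
\end{equation}
We shall construct primitives on $B^i$ of norm less than $1$. Let $s=1/N$ be small, and let $i$ be large depending on $s$. Constants are independent of $s$ and $i$.

\emph{Step 1: concentration in a tube.} Apply Lemma~\ref{decompose} on $B^i$, with the atlas $K_T(I^k\times V^N)$ and minimal primitives. Now $R$ denotes the constant of this atlas. We get
$$\omega_i=Wc_i+d\beta_i,$$
where $c_i$ is a coboundary. The balls $B_{LRs}(x_a)$ lie in $B_L(o_i)$ and have bounded overlap. By Lemma~\ref{reduce}(i) and \eqref{normal}, $\sum_ae_a^2\le C$. Hence
$$\|\beta_i\|\le Cs,\qquad|c_i|\le Cs^{p-n/2}.$$

Along a subsequence, $c_i$ converges to a coboundary $c$. By \eqref{finite}, $W(c_i-c)$ has a primitive whose norm tends to zero. If $a=(l,v)$ and $|v|>R$, then $e_a\to0$ as $i\to\infty$, by Lemma~\ref{reduce}(iii) and \eqref{normal}. Thus $c$ is supported on tuples all of whose vertices satisfy $|v|\le R+T$.

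\emph{Step 2: the Euclidean factor.} Write $c=\delta b+\pi^*\bar c$ by Lemma~\ref{contract}, and put $\gamma_i^s=Wb$. Then
$$Wc=d\gamma^s_i+W^s\bar c,\qquad|\bar c|\le Cs^{p-m/2}.$$
For $t\in[s,1]$, the tube $B^i\cap\{|\mathbf z|\le Ct\}$ is covered by $O(t^{-k})$ balls of radius $O(t)$. So its volume is $O(t^m)$. Together with \eqref{Wbound}, this gives
\begin{equation}\label{thin}
\|\gamma^s_i\|\le C,\qquad\sup|\gamma^s_i|\le Cs^{-n/2},\qquad\vol(\supp\gamma^s_i)\le Cs^m .
\end{equation}

\emph{Step 3: the conical factor.} We claim that $W^s\bar c$ has a primitive on $B^i$ of norm at most $Cs^{1/2}$. For large $N$, the extension of $\bar c$ by zero is a cocycle on $K_T(V)$. It is supported in a finite set independent of $s$.

Suppose $p<m$. Apply Lemma~\ref{vanish} to a basis of the finite dimensional space of such cocycles. We obtain $\bar c=\delta\bar b$ on $K_{10}(V)$, with $|\bar b|\le C|\bar c|$ and $\bar b$ supported in a fixed finite set. The primitive $W^s\bar b$ has norm at most $Cs^{1-p}s^{m/2}|\bar c|\le Cs$.

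Suppose $p\ge m$, so that $p-m/2\ge1/2$. Regard $\varphi$ as a partition of unity on $B^i\times[s,1]$. The corresponding transform of $\bar c$ is a closed form $W^t\bar c+dt\wedge\eta_t$. Hence
$$W^s\bar c=W^1\bar c-d\int_s^1\eta_t\,dt .$$
By \eqref{product} and the bound for the volume of the tubes,
$$\|\eta_t\|\le Ct^{m/2-p}|\bar c|\le C(s/t)^{p-m/2}\le C(s/t)^{1/2}.$$
So the integral has norm at most $Cs^{1/2}$. On $B^i$, the form $W^1\bar c$ involves only vertices with $|v|\le7$. On this fixed finite complex $\bar c$ is a coboundary, being a restriction of $c$. By \eqref{finite}, $W^1\bar c$ has a primitive of norm at most $C|\bar c|\le Cs^{1/2}$. The claim is proved.

\emph{Step 4: averaging over scales.} For each small $s$, every subsequence has a further subsequence along which
$$\omega_i=d(\gamma^s_i+\rho^s_i)\ \text{ on }B^i,\qquad\limsup_i\|\rho^s_i\|\le Cs^{1/2},$$
with $\gamma_i^s$ as in \eqref{thin}. For $s'<s$, \eqref{thin} gives
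$$|\langle\gamma^s_i,\gamma^{s'}_i\rangle|\le Cs^{-n/2}(s')^{m/2}.$$
Given $\ell$, choose $s_1>\dots>s_\ell$ decreasing so fast that all these inner products are at most $1/\ell$. Average the $\ell$ primitives along a common subsequence. By \eqref{normal},
$$1\le C\ell^{-1/2}+Cs_1^{1/2}.$$
This is false for $\ell$ large and $s_1$ small. Hence $A$ is uniformly bounded, and $(P_p)$ holds.
\end{proof}

\subsection{Applications to sequences with curvature bounded below}

\begin{theorem}\label{main}
There is $\varepsilon_n>0$ with the following property. Let $M_i$ be closed connected $n$-manifolds which satisfy \eqref{class} and converge to $X$ in the Gromov--Hausdorff topology. Assume one of the following:
\begin{itemize}
\item[(a)] the sectional curvatures of all $M_i$ are at least $-1$;
\item[(b)] $\Theta>1-\varepsilon_n$ everywhere on $X$, as is the case when $X$ is a smooth Riemannian manifold;
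\item[(c)] the family $\{M_i\}$ is uniformly locally acyclic.
\end{itemize}
Then $\Delta_X$ has compact resolvent, and
$$\lambda^p_j(M_i)\to\lambda^p_j(X)\qquad\text{for all }0\le p\le n,\ j\ge1 .$$
Along a subsequence, ordered orthonormal bases of eigenforms converge strongly to an orthonormal basis of eigenforms of $\Delta_X$. For large $i$, the space of harmonic $p$-forms on $X$ has dimension $b_p(M_i)$.
\end{theorem}

\begin{proof}
Case (c) follows from Theorems~\ref{stability} and~\ref{poincare}. We show that (a) and (b) imply (c).

In case (a), Grove and Petersen \cite{GP} provide $\Lambda,r_0$, depending only on $n,v_0,D$, such that $B_r(x)$ is contractible in $B_{\Lambda r}(x)$ for $r\le r_0$. This gives both conditions of Definition~\ref{acyclic}.

In case (b), use the compactness of $X$, volume convergence and the Bishop--Gromov inequality. They give $r_1>0$ such that $\mathcal V(x,r)\ge1-2\varepsilon_n$ for all $x\in M_i$, $r\le r_1$ and large $i$. Small balls of almost maximal volume are Gromov--Hausdorff close to Euclidean balls, relative to their radius \cite{Co,CC1}. So, if $\varepsilon_n$ is small, Lemma~\ref{flat} applies after rescaling to all balls below a fixed radius. This gives (c) with $\Lambda=2$.
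\end{proof}

On a singular space, the exterior derivative on the regular part may have several closed extensions, with different Laplacians. We finally show that this does not happen here. A closed set $\Sigma\subset X$ has \emph{zero capacity} if there are Lipschitz functions $\chi_j:X\to[0,1]$, vanishing near $\Sigma$, with $\chi_j\to1$ almost everywhere and $\|d\chi_j\|\to0$.

\begin{theorem}\label{stokes}
Let $X$ be as in Theorem~\ref{main}, and let $\Sigma\subset X$ be a closed set of zero capacity.
\begin{itemize}
\item[(i)] The Lipschitz forms vanishing near $\Sigma$ are a core for $d$.
\item[(ii)] Let $u,w\in L^2$. Suppose that $\chi u\in\dom d$ and $d(\chi u)=d\chi\wedge u+\chi w$ for every Lipschitz function $\chi$ vanishing near $\Sigma$. Then $u\in\dom d$ and $du=w$.
\end{itemize}
\end{theorem}

\begin{proof}
Lipschitz forms are bounded, so multiplying them by $\chi_j$ proves (i).

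For (ii), let $\mathcal G=L^\infty\cap\dom d^*$. For $g\in\mathcal G$ we may pass to the limit in $\langle d(\chi_ju),g\rangle=\langle\chi_ju,d^*g\rangle$, obtaining $\langle w,g\rangle=\langle u,d^*g\rangle$. So it suffices to prove that $\mathcal G$ is a core for $d^*$. Since $\dom Q$ is a core, we need only approximate a given $f\in\dom Q$.

The proof of Theorem~\ref{stability} provides smooth forms $f_i\to f$ with $\|d^*f_i\|$ bounded. The oriented covers of the $M_i$ satisfy \eqref{class} with a larger $D$. They are uniformly locally acyclic, because small balls lift diffeomorphically. Apply Corollary~\ref{split} to $*f_i$ on these covers, undo the Hodge star, and average over the deck group. This gives
$$f_i=g_i+\beta_i+z_i,\qquad z_i=g_i'+d^*\gamma_i,\qquad d^*g_i'=0,$$
with $\|\beta_i\|\le Cs$, $\|d^*g_i\|\le C$, $\|g_i'\|\le C_s$ and $\|\gamma_i\|\le C_ss'$. For fixed $s,s'$, the forms $g_i,g_i'$ are pointwise bounded, uniformly in $i$.

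Take weak limits $g,g',\beta,z$ along a subsequence. By Theorem~\ref{transform}(i) and (iii), $g,g'\in\mathcal G$, $d^*g'=0$ and $\|d^*g\|\le C$. Moreover
$$|\langle z-g',P\theta\rangle|\le C_ss'\|Pd\theta\| .$$
Letting $s'\to0$, we see that $(f-\beta,d^*g)$ lies in the weak closure of the graph of $d^*|_{\mathcal G}$, which equals its norm closure. Letting $s\to0$, we get the same for $(f,d^*f)$.
\end{proof}

In case (a), $X$ is an Alexandrov space without boundary. Its almost regular points form an open Lipschitz manifold $X^*$ whose complement has zero capacity \cite{KMS}. By mollification in charts, (ii) applies to every $L^2$-form whose distributional differential on $X^*$ is in $L^2$. Thus the minimal and maximal extensions of the exterior derivative on $X^*$ both equal $d$. The form Laplacian of $X$ is therefore independent of the choice of extension, and Theorem~\ref{main}(a) answers the convergence question of \cite{Lo}.

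\begin{remark}\label{last}
For $n\ge4$, Theorem~\ref{main} is false under \eqref{class} alone. Perelman \cite{Pe} constructed $4$-manifolds $N_i$ satisfying \eqref{class} with $b_2(N_i)\to\infty$, and one can multiply them by a flat torus. For $n\ge5$ the failure also affects the positive spectrum: on $N_i\times T^{n-4}$, a fixed positive eigenvalue on $2$-forms has multiplicity at least $b_2(N_i)$. Our proof uses compactness and gives no rate of convergence. It also does not cover Alexandrov spaces that are not noncollapsed limits of smooth manifolds.
\end{remark}

\end{document}
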